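\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathfrak s}
\newcommand{\B}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title[A Markov theorem for 4--manifolds]{Elimination of wrinkles in dimension 4\\ and a Markov theorem for 4--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A relation among Dehn twists on a surface with boundary determines a closed smooth 4--manifold with a spin$^c$ structure. We prove that closed spin$^c$ 4--manifolds correspond bijectively to such relations modulo Hurwitz equivalence and a single \emph{stabilization}, which attaches a 1--handle to the surface and appends one Dehn twist together with its inverse. The main step concerns homotopies of achiral Lefschetz fibrations that pass through maps with \emph{wrinkles}. We convert every such homotopy into a sequence of Hurwitz moves, stabilizations and destabilizations by performing surgery on the fibers.
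\end{abstract}

\maketitle

\section{Introduction}

Maps to surfaces allow one to describe smooth 4--manifolds by curves on a fiber. Such a description becomes a classification once the moves relating different descriptions are known. Generic homotopies of these maps were analyzed by Lekili~\cite{Le}, Williams~\cite{Wi1} and Gay--Kirby~\cite{GK2}. Williams~\cite{Wi2} gave four moves relating the surface diagrams of homotopic maps, and Behrens and Hayano~\cite{BH} expressed those involving cusp merges in terms of mapping class groups. They also exhibited two diagrams of~$S^4$ which are not related by these moves because the maps are not homotopic. Trisections~\cite{GK3} do not depend on a homotopy class, but their diagrams have to satisfy a condition involving the recognition of 3--manifolds.

Perhaps the simplest description is by a product of Dehn twists equal to the identity. Building on work of Harer~\cite{Har}, Etnyre and Fuller~\cite{EF} showed that every closed oriented 4--manifold contains a circle whose complement is an achiral Lefschetz fibration over~$S^2$. Their construction matches two open books by a sequence of Hopf plumbings, so a uniqueness theorem has to compare different such sequences. This difficulty was pointed out, for a related construction, by Gay and Kirby~\cite[Question~7.1]{GK1}. The closest earlier uniqueness result is due to Apostolakis, Piergallini and Zuddas~\cite{APZ}. It treats fibrations over the disk, uses a further move besides stabilization, and classifies 2--handlebodies up to deformations without 3--handles. Auroux's stable classification~\cite{Au} is of a different kind, since its stabilization changes the manifold.

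There are two classical models for the answer one would hope for. Markov's theorem classifies links by braids up to conjugation and stabilization. The theorem of Giroux and Goodman~\cite{GG} classifies spin$^c$ 3--manifolds by open books up to Hopf plumbing. We prove the corresponding statement in dimension four.

\subsection*{Statement of results and outline}
A \emph{page} is a compact, connected, oriented surface~$P$ with non-empty boundary. We write $\Mod(P)$ for its mapping class group relative to~$\partial P$. A \emph{relation} is a tuple
\[
r=(P;\,t_{c_1}^{\pm1},\dots,t_{c_n}^{\pm1})
\]
whose product is $1\in\Mod(P)$, where the simple closed curves $c_i$ are non-zero in~$H_1(P)$. \emph{Hurwitz equivalence} is generated by orientation preserving diffeomorphisms of pages and the moves $(x,y)\mapsto(xyx^{-1},x)$ on adjacent letters. A \emph{stabilization} attaches a 1--handle to~$P$ and appends the pair
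\[
(t_c,\,t_c^{-1}),
\]
where $c$ is any simple closed curve crossing the cocore of the handle once. Two relations are \emph{stably equivalent} if they become Hurwitz equivalent after stabilizing each of them finitely many times. In Section~\ref{S:general} we associate to~$r$ a closed 4--manifold $X(r)$ and a spin$^c$ structure~$\s(r)$.

\begin{maintheorem}\label{T:A}
The assignment $r\mapsto(X(r),\s(r))$ induces a bijection from the stable equivalence classes of relations to the diffeomorphism classes of closed, connected, oriented, smooth spin$^c$ 4--manifolds.
\end{maintheorem}

Surjectivity is a small refinement of~\cite{EF}, and the new content is injectivity. In Section~\ref{S:A} we show that two fibrations of the same spin$^c$ manifold become formally homotopic after stabilization. The wrinkling theorem of Eliashberg and Mishachev~\cite{EM1} then joins them by a \emph{wrinkled homotopy}. This reduces Theorem~\ref{T:A} to our second result.

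\begin{maintheorem}\label{T:B}
If two fibrations are joined by a wrinkled homotopy, then their relations are stably equivalent.
\end{maintheorem}

Section~\ref{S:bouquets} contains the required facts about surfaces, and Theorem~\ref{T:B} is proved in Sections~\ref{S:tails} and~\ref{S:monodromy}. A technical lemma is deferred to Appendix~\ref{S:appendix}, and Section~\ref{S:applications} records some consequences. The idea of subdividing a bad region and paying one stabilization for each piece comes from the braiding of links and surfaces~\cite{LR,Ka}. Wrinkles were previously combined with surgery on fibers in~\cite{EGM}, where the total space changes by a cobordism.

\section{Generalities about Relations and Fibrations}\label{S:general}

This section fixes terminology and states the wrinkling theorem in the form we need. Handles are always attached to surfaces compatibly with the orientations.

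\subsection{The manifold of a relation}
By a \emph{fibration} we mean a smooth map $f\colon Z\to S^2$ from a compact oriented 4--manifold with the following properties. Its regular fiber is a page~$P$, and near $\partial Z=\partial P\times S^2$ it is the projection. Its critical points lie in distinct fibers and have the model $(z,w)\mapsto z^2+w^2$ in charts of either orientation. Its vanishing cycles are non-zero in~$H_1(P)$. Monodromy identifies isomorphism classes of fibrations with Hurwitz classes of relations; see~\cite[\S8.2]{GS}, and recall that the components of $\operatorname{Diff}(P,\partial P)$ are contractible~\cite{ES}. If $f$ corresponds to~$r$, we put
\[
X(r)=Z\cup(\partial P\times D^3)
\]
and call $f$ a fibration \emph{of}~$X(r)$.

Away from the critical points, $TZ\cong\ker(df)\oplus f^*TS^2$ is a sum of complex line bundles. Twist the resulting spin$^c$ structure by the pullback of the line bundle of degree~$-1$ on~$S^2$. The twisted structure has first Chern class $e(\ker df)$, which vanishes on~$\partial Z$. It therefore extends over $\partial P\times D^3$ and over the critical points. The extension is unique, and we denote it by~$\s(r)$.

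\begin{lemma}\label{L:stab}\leavevmode
\begin{enumerate}[(i)]
\item Stable equivalence is the equivalence relation generated by Hurwitz equivalence and stabilization.
\item If $r'$ is a stabilization of~$r$, there is a spin$^c$ diffeomorphism $X(r')\to X(r)$ which identifies the two fibrations near a slightly shrunken copy of the page of~$r$.
\end{enumerate}
\end{lemma}
\begin{proof}
A pair $(t_c,t_c^{-1})$ can be moved past any letter by Hurwitz moves. Hence two stabilizations of the same relation, made with disjoint feet, can be performed in either order. Stabilizations can also be transported along Hurwitz equivalences. This proves~(i).

For~(ii), let $W$ be the part of the fibration of~$r$ over a disk containing all critical values. Then $X(r)$ is the union of~$W$ and a 1--handlebody. In~$X(r')$, all letters but the last describe $W$ with a canceling pair of handles added, and the last letter describes a 1--handlebody. Every diffeomorphism of the boundary of a 1--handlebody extends over it~\cite{LP}, so the identity of~$W$ extends to a diffeomorphism. It preserves the spin$^c$ structures because $H^2(X(r))\to H^2(W)$ is injective.
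\end{proof}

\subsection{Wrinkled homotopies}
Put $\B=[0,1]\times S^2$. We regard a homotopy $(f_t)$ as a map $F\colon[0,1]\times Z\to\B$. A \emph{wrinkle} of~$F$ is an open set on which, in level preserving coordinates on source and target and after reparametrizing~$t$, the map is
\begin{equation}\label{E:model}
(t,u,x,y,z)\longmapsto(t,u,v),\qquad v=p(x)+Q(y,z).
\end{equation}
Here $p(x)=x^3-3\eps x$ and $\eps=1-t^2-u^2$, and the domain is some neighborhood of the \emph{membrane} $\{x^2\le\eps,\ y=z=0\}$. The wrinkle is \emph{indefinite} if $Q=yz$ and \emph{definite} if $Q=y^2+z^2$. The image of the membrane is the \emph{lens}
\[
\Lambda=\{\eps\ge0,\ |v|\le2\eps^{3/2}\}.
\]
Its upper and lower faces consist of fold values. They meet along the \emph{equator} $\{\eps=v=0\}$, which consists of cusp values together with the points where the wrinkle is born and dies.

\begin{definition}[Wrinkled homotopies]
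A homotopy between fibrations is \emph{wrinkled} if it is constant near~$\partial Z$ and its critical points consist of arcs of Lefschetz critical points, of either sign, and of finitely many disjoint wrinkles in $\{0<t<1\}$.
\end{definition}

\begin{theorem}[Eliashberg--Mishachev \cite{EM1}; see also the appendix of \cite{EM2}]\label{T:EM}
Let $M$ be a compact 4--manifold, and let $A_t\colon TM\to TS^2$, $t\in[0,1]$, be a family of fiberwise surjective bundle maps covering maps~$g_t$. Suppose that $A_t=dg_t$ near $\partial([0,1]\times M)$. Then there is a family of maps which agrees with $(g_t)$ near $\partial([0,1]\times M)$ and whose only critical points are those of finitely many disjoint wrinkles.
\end{theorem}

Our definition requires each lens to be embedded, which can be arranged by the chopping of wrinkles in~\cite{EM1}. Different lenses may overlap, and the fibers may have closed components.

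\section{From Diffeomorphisms to Wrinkled Homotopies}\label{S:A}

In this section we deduce Theorem~\ref{T:A} from Theorem~\ref{T:B}. We first make two fibrations of a manifold~$X$ agree near a fiber and then compare their differentials.

\subsection{Matching the pages}
Let $\Pi$ be the fundamental group of the oriented frame bundle of~$X$, and let $\zeta\in\Pi$ be the central element coming from the generator of $\pi_1\mathrm{SO}(4)$. A \emph{marking} of a page~$P$ is a conjugacy class of surjections $\rho\colon\pi_1(UP)\to\Pi$ sending the fiber of the unit tangent bundle~$UP$ to~$\zeta$. A regular fiber of a fibration of~$X$ is normally framed and carries~$\pi_1X$, so it has a natural marking. For an immersed closed curve~$c$ we write $\rho(c)$ for the value on its tangent lift.

An \emph{extension} of a marked page attaches a 1--handle and extends the marking. It is a \emph{Hopf extension} if $\rho(c)=1$ for some simple closed curve~$c$ crossing the cocore once. Along the vanishing cycle $(\cos\theta,\sin\theta)$ of $z^2+w^2$, the natural frame varies by a loop in~$\mathrm{SU}(2)$. Thus $\rho=1$ on all vanishing cycles. By Lemma~\ref{L:stab}, every Hopf extension of a fiber is realized by a stabilization.

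\begin{lemma}\label{L:marking}
Any two marked pages have a common iterated Hopf extension.
\end{lemma}
\begin{proof}
Two Hopf extensions of the same page commute, so having a common iterated Hopf extension is an equivalence relation. The boundary sum of two marked pages is an iterated extension of both. It therefore suffices to compare $P$ with an arbitrary extension $P\cup h$.

Since the marking of~$P$ is surjective, there is a generic immersed closed curve~$c$ running once over~$h$ with $\rho(c)=1$. Follow $c$ from one foot of~$h$ into~$P$ up to the first double point. Make a Hopf extension along a short boundary parallel arc of~$P$ whose ends lie on the two sides of this foot. Reroute the other branch through the double point so that it runs beside the initial segment of~$c$, over the new handle, and back. This removes the double point, creates no others, and changes $\rho(c)$ by a power of~$\zeta$.

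Eventually $c$ is simple and $\rho(c)\in\{1,\zeta\}$. If necessary, make one more boundary parallel Hopf extension beside a foot of~$h$ and band sum $c$ with its curve. This multiplies $\rho(c)$ by~$\zeta$. The final page is an iterated Hopf extension of $P\cup h$. Attaching $h$ last shows that it is also one of~$P$.
\end{proof}

\subsection{Matching the differentials}

\begin{proposition}\label{P:formal}
Let $f_0,f_1$ be fibrations of~$X$ inducing the same spin$^c$ structure. After stabilizations and isomorphisms they are joined by a wrinkled homotopy.
\end{proposition}
\begin{proof}
By Lemma~\ref{L:marking} we may assume that their fibers over a common regular value are the same marked page~$P$. After further common Hopf extensions, $\partial P$ is connected and each fibration has at least two critical points of each sign.

Let $D$ be a small disk about the regular value. Each fibration gives an embedding of the 1--handlebody $(P\times D)\cup(\partial P\times D^3)$ in~$X$. The markings agree, so these embeddings induce homotopic maps of frame bundles. By general position for graphs and uniqueness of tubular neighborhoods they are isotopic. Hence we may assume that $f_0$ and $f_1$ have the same domain~$Z$, agree near $P\cup\partial Z$, and have the same preimage of~$D$. In particular they are homotopic relative to $P\cup\partial Z$.

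Use this homotopy to identify $f_0^*TS^2$ and $f_1^*TS^2$ with one bundle~$E$. Then $A_i=df_i$ is a section, with isolated singularities, of the bundle of surjections $TZ\to E$. The fiber of this bundle is equivalent to $V=\mathrm{SO}(4)/\mathrm{SO}(2)$. We have $\pi_1V=0$ and $\pi_2V=\Z$, and the projection to the Grassmannian $S^2\times S^2$ is an isomorphism on $\pi_3$ and~$\pi_4$. Around a critical point, $\ker(df)$ is given by the Hopf map into one of the two factors, depending on the sign. The indices $\iota_\pm$ of the two kinds of critical points therefore form a basis of~$\pi_3V$, and the compositions $\iota_\pm\circ\eta$ with the generator $\eta\in\pi_4S^3$ generate~$\pi_4V$.

We claim that $A_0$ can be deformed to~$A_1$ relative to~$\partial Z$, with the singular points and their charts allowed to move.

\emph{The 2--skeleton.} Let $d\in H^2(Z,\partial Z)$ be the primary difference. The map $V\to\mathrm{SO}(4)/\mathrm U(2)$ is an isomorphism on~$\pi_2$. Hence the image of~$d$ in $H^2(Z)$ is, up to sign, the difference of the spin$^c$ structures, which is zero. Thus $d$ comes from $H^1(\partial Z)=\Z$ and is detected by its value on $[P,\partial P]$. This value is zero because $A_0=A_1$ along~$P$.

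\emph{The 3--skeleton.} Decompose $Z$ into handles relative to~$\partial Z$, with a single 4--handle containing all singular points. Moving a singular point around the loop dual to a 3--handle changes the difference on that handle by~$\pm\iota_\pm$. So we can make the sections agree outside the 4--handle. Their total indices are then equal, so they have the same number of singular points of each sign. Move these points and their charts until they coincide.

\emph{The top cell.} The complement of small balls about the singular points in the 4--handle is obtained from its boundary by attaching arcs and one 4--cell. The remaining difference thus lies in~$\pi_4V$. Bring two singular points of the same sign close together. After a homotopy, $A_0=L\circ\varphi_0$ on a ball $D^4$ containing them. Here $L$ is the linear map sending a point to the differential of the Lefschetz model at that point, and $\varphi_0\colon D^4\to\R^4$ has two zeros, near each of which it is a translation.

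Interchange the zeros by a homotopy $\varphi_s$ through maps of this kind, fixed on~$\partial D^4$. Then $\varphi_1$ differs from~$\varphi_0$ by~$\eta$. Otherwise the homotopy would close up to a map $S^1\times D^4\to\R^4$ whose zero set is one circle with the Lie framing. Linear interpolation with the constant family would give a framed cobordism to two such circles, which is impossible. So the interchange changes $A_0$ by $\iota_\pm\circ\eta$, and the claim follows.

Finally, deform the underlying homotopy of maps near the moving singular points so that it is the Lefschetz model there, with differential~$A_t$. By an ambient isotopy we may keep these points fixed. Now apply Theorem~\ref{T:EM} to the complement of small balls about them.
\end{proof}

\subsection{The proof of Theorem~\ref{T:A}}
The map is well defined by Lemma~\ref{L:stab}. It is injective by Proposition~\ref{P:formal} and Theorem~\ref{T:B}.

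For surjectivity we follow~\cite[\S5]{EF}. Given $(X,\s)$, let $W$ be the union of the handles of index at most two. By Harer's theorem it is an achiral Lefschetz fibration over the disk with bounded fibers, given by a word~$w$. As in~\cite{EF}, one can add a positive and a negative Hopf band and slide a vanishing cycle over both. This preserves~$W$, makes the cycle homologically non-trivial, and changes its rotation number by~$\pm2$, with either sign available. The induced spin$^c$ structure changes by plus or minus the class dual to the cocore of that 2--handle. These classes generate~$H^2(W)$, so we may assume that the fibration induces~$\s|_W$.

The open book on $\partial W=\#^kS^1\times S^2$ now induces the same spin$^c$ structure as an open book with trivial monodromy. By~\cite{GG}, open books inducing the same spin$^c$ structure become isotopic after positive and negative Hopf plumbings. We obtain a page on which $ww'$ and $w''$ have the same product, where $w'$ and $w''$ consist of the plumbed twists. The relation $r=ww'(w'')^{-1}$ describes the union of~$W$ and a 1--handlebody. As in Lemma~\ref{L:stab}, it follows that $(X(r),\s(r))\cong(X,\s)$. \qed

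\section{Surgery on Bouquets of Curves}\label{S:bouquets}

The proof of Theorem~\ref{T:B} rests on three facts about surfaces. Write $S_a$ for the result of surgery on a simple closed curve~$a$ in an oriented surface~$S$. Suppose that $a$ and $b$ meet transversely in one point. Surgery on either curve turns a regular neighborhood of $a\cup b$ into a disk. So there is a \emph{canonical identification} $S_a\to S_b$, unique up to isotopy, which is the identity outside this neighborhood. It is the identification associated with a fold merge in~\cite[\S5.4]{BH}.

A \emph{bouquet} is a collection of simple closed curves which pass through a common point, are pairwise transverse there, and are otherwise disjoint. A regular neighborhood of a bouquet $\{a,b,c\}$ is a torus with two holes. Each boundary component runs once along each of the three curves. The two components become isotopic in~$S_a$, and we denote either by~$[abc]$. The first lemma is the combinatorial form of Lekili's observation~\cite{Le} that a Lefschetz critical point deforms to a circle with three cusps.

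\begin{lemma}\label{L:three}
The composition $S_a\to S_b\to S_c\to S_a$ is $t_{[abc]}^{\pm1}$.
\end{lemma}
\begin{proof}
Model the neighborhood~$N$ on the flat torus, with $a,b,c$ of slopes $0,\infty,1$ through the origin and a hole in each complementary triangle. Let $s_a,s_b,s_c$ be disjoint arcs from the first hole to the second, each crossing only the indicated curve. Their ends have the same cyclic order on both holes, and we space them equally.

The identification $N_a\to N_b$ fixes~$s_c$. In the annulus~$N_b$ the arcs $s_c$ and $s_a$ are disjoint. We can slide the first onto the second by moving one end through a third of a turn and the other through two thirds of a turn, in the same direction around the annulus. The next identification fixes~$s_a$, and we repeat the slide with the labels permuted cyclically. After three slides we are back at~$s_c$, and its ends have made one and two full turns. Hence the composition is a single twist of the annulus.
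\end{proof}

\begin{lemma}\label{L:four}
Let $N$ be a regular neighborhood of a bouquet $\{a,b,c,d\}$. Then $N_a$ is a one-holed torus, in which $[abc]$ and $[abd]$ meet once up to isotopy.
\end{lemma}
\begin{proof}
Order and orient the curves as $\gamma_1,\dots,\gamma_4$ so that $\gamma_i\cdot\gamma_j=1$ for $i<j$. This form is unimodular, so $N$ has genus two and one boundary component. For $i<j<k$ the class of $[\gamma_i\gamma_j\gamma_k]$ is $\pm(\gamma_i-\gamma_j+\gamma_k)$. It pairs to zero with these three curves and to~$\pm1$ with the fourth. Thus $[abc]\cdot[abd]=\pm1$, and in a one-holed torus this implies geometric intersection number one.
\end{proof}

\begin{lemma}\label{L:two}
In a one-holed torus, suppose that $a,b$ meet once and that $a',b'$ meet once. If the words $(t_a^{\pm1},t_b^{\pm1})$ and $(t_{a'}^{\pm1},t_{b'}^{\pm1})$, with any choice of the four signs, have the same product~$\phi$, then they are related by Hurwitz moves.
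\end{lemma}
\begin{proof}
The abelianization of the mapping class group is~$\Z$, so the exponent sums agree. After a Hurwitz move the signs agree in order. Some $g\in\mathrm{PSL}_2(\Z)$ takes the slopes $(a,b)$ to $(a',b')$, and it commutes with the image $\bar\phi$ of~$\phi$. Now $\bar\phi$ either has order three or is hyperbolic of trace~$\pm3$, hence not a proper power. In both cases it generates its centralizer. So the second word is a conjugate of the first by a power of~$\phi$. Conjugation by~$\phi$ is the square of a Hurwitz move.
\end{proof}

\section{Elimination of Wrinkles I: Sites and Tails}\label{S:tails}

Fix a wrinkled homotopy~$F$, constant for $t$ near $0$ and~$1$, and write $F_b$ for the fiber over $b\in\B$. A fold can be neutralized by surgery on a curve that meets its vanishing cycle once. We will obtain such curves by making holes in the fibers and joining them by handles. The holes exist only over parts of~$\B$, and further surgeries are needed to compensate for their appearance. This section chooses the holes and the curves. Families of arcs and disks are smooth in each fiber and continuous in~$b$.

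By a \emph{ball} in $(0,1)\times S^2$ we mean the image of a round ball in~$\R^3$ under a smooth embedding along which $t$ is a function of the height with positive derivative. A \emph{site} is a ball~$B$ together with a section of~$F$ near~$B$ consisting of interior regular points. We call its values the \emph{centers} of the site.

\subsection{Arcs through the wrinkles}
To each wrinkle we attach a compact region $\Lambda^*\subset\B$ and arcs $\kappa_b\subset F_b$ for $b\in\Lambda^*$. We use the coordinates~\eqref{E:model} and a small $\delta>0$, so that everything takes place near the membrane.

\subsubsection*{Indefinite wrinkles}
Put $\Lambda^*=\Lambda$. Let $\xi(b)$ be the middle root of $p(x)=v$, extended continuously to a neighborhood of~$\Lambda$. Put
\[
\kappa_b=\{x=\xi(b),\ y=0,\ |z|\le\delta\}.
\]
Its ends extend to the sections $x=\xi(b)$, $z=\pm\delta$, $y=(v-p(x))/z$. We use these as two sites, over a ball close to~$\Lambda^*$ which contains $\Lambda^*$ in its interior.

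\subsubsection*{Definite wrinkles}
Here the local fibers are the surfaces of revolution $y^2+z^2=v-p(x)$. Write $m_b(x)=(x,\sqrt{v-p(x)},0)$ for the points of a meridian. Define a crescent on top of the lens by
\[
\Lambda^*=\{\eps\ge0,\ 2\eps^{3/2}\le v\le(2+\delta)\eps^{3/2}\},
\qquad R=\Lambda\cup\Lambda^*.
\]
For $b\in R$ let $\xi(b)$ be the middle root of $p(x)=\min\{v,(2-\delta)\eps^{3/2}\}$, and put $q(b)=m_b(\xi(b))$. This is a regular point unless $b$ lies on the closed lower face. Over the lens it lies on the piece of the fiber between the two larger roots of $p(x)=v$.

We take one site, with centers $m_b(-\sqrt{\max(\eps,0)}-\delta)$, over a ball close to~$\Lambda^*$ which contains $\Lambda^*$ in its interior. For $b\in\Lambda^*$ let $\kappa_b$ be the part of the meridian from this center to~$q(b)$. Over the upper face of the lens it passes through the fold point.

\subsection{Exits}
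Let $\Omega_b$ be $F_b$ with its critical points removed. An \emph{exit} of~$\Omega_b$ is one of the following: a boundary component, a point $q(b)$ with $b\in\Int R$, or the center of a site with $b\in\Int B$.

\begin{lemma}\label{L:exits}
One can add finitely many sites so that every component of every $\Omega_b$ contains an exit. The centers of the new sites are disjoint from each other, from the old centers, and from all $\kappa_b$ and~$q(b)$.
\end{lemma}
\begin{proof}
For $t$ near $0$ or~$1$ every component has boundary, because the vanishing cycles are homologically non-trivial. No component is contained in a small neighborhood of a Lefschetz arc or an indefinite membrane. Indeed, the models have the forms $zw$ and $p(x)+yz$, and one can leave along a hyperbola or an axis. A component contained in a small neighborhood of a definite membrane is the piece between the two larger roots, and it contains the exit~$q(b)$. Hence there is a compact set of interior regular points, with $0<t<1$, which meets every component without an exit.

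Cover this set by finitely many boxes $D^2\times C$, with $C\subset\B$ compact, near which $F$ is the projection. Treat the boxes in turn. The centers, arcs and points chosen so far form a closed set that is nowhere dense in each fiber. So each $b\in C$ is interior to a ball~$B$ for which some constant section $\{x\}\times B$ avoids this set. Choose finitely many such balls whose interiors cover~$C$, and perturb the points~$x$ to make them distinct.
\end{proof}

Thicken the centers to small disjoint families of disks $\{|w|\le3\}$ in the fibers. We arrange that they avoid the points~$q(b)$ and the arcs~$\kappa_b$, except that an arc ending at a center enters its disk along the positive imaginary axis. Fix short open arcs $J$ and~$T$ of the circle $|w|=3$ about $3$ and~$-3$. For $b\in\Int R$ replace $q(b)$ by its circle of tangent directions. Parametrize these circles continuously, up to the top of the crescent, so that $\kappa_b$ ends at a constant point.

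\subsection{Tails}
An \emph{exit point} over~$b$ is a point of~$\partial P$, a point of the circle replacing $q(b)$ for $b\in\Int R$, or a point of the arc~$T$ of a site with $b\in\Int B$.

\begin{definition}[Tails]
A \emph{tail} of a site over $b\in B$ is an embedded arc in~$\Omega_b$ from its arc~$J$ to an exit point. Apart from its ends, it must avoid the boundary, the disks of all sites whose balls contain~$b$, and all points~$q(b)$. It must be disjoint from all arcs~$\kappa_b$. In a \emph{family} of tails both ends are required to be constant.
\end{definition}

\begin{proposition}\label{P:tails}
The ball of each site can be divided into the cells of a generic Voronoi decomposition, and each closed cell~$\Delta$ can be given a family of tails over~$\Delta$, so that over every $b\in\B$ all the tails present are pairwise disjoint. All their ends can be chosen distinct.
\end{proposition}
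\begin{proof}
Treat the sites in turn, regarding the tails of earlier sites as obstacles. We first check that the current site has a tail over each $b\in B$.

Compactify $\Omega_b$ by adding a point to each end. The union of the disks, the arcs~$\kappa_b$ and the points~$q(b)$ then has a closure with contractible components, so it does not separate any component. By Lemma~\ref{L:exits} there is a path in its complement from~$J$ to an exit point. If this path meets an earlier tail, stop just before the first intersection and run beside that tail to a nearby exit point. This gives the required tail.

All obstacles are closed subsets of the total space, and being an exit point is an open condition on~$b$. So every tail extends to a family over a neighborhood of~$b$ in~$B$. By Lemma~\ref{L:cover} there is a finite open cover of~$B$ with families of tails which are disjoint on overlaps. Identify $B$ with a round ball and take a generic Voronoi decomposition so fine that each closed cell lies in one member of the cover. Give each cell its own nearby parallel copy of the corresponding family.
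\end{proof}

We extend each tail to the \emph{holes} $\{|w|<1\}$. At its initial point in~$J$, continue along the straight line through $w=2$ until it reaches $|w|=1$. If the tail ends in some arc~$T$, continue radially to $|w|=1$. Extended tails of the same site cross transversely at $w=2$, and there are no other intersections.

\section{Elimination of Wrinkles II: The Monodromy}\label{S:monodromy}

We can now prove Theorem~\ref{T:B}. We replace the fibers by surfaces that form a local system off a graph in~$\B$ and follow its monodromy as $t$ increases. Since only the monodromy matters, no new smooth map has to be constructed.

\subsection{The modified fibers}
There is an \emph{auxiliary circle} for each site, namely $|w|=1$, with \emph{region}~$B$. There is also one for each definite wrinkle, namely the circle at~$q(b)$, with region~$R$. Choose a 1--handle for each cell~$\Delta$, joining the ends of its extended tail, with region~$\Delta$. Choose another for each wrinkle, joining the points where $\kappa_b$ meets auxiliary circles, with region~$\Lambda^*$. All feet are constant and distinct. Over the region of a handle~$h$, its core and its arc form a closed curve~$\gamma_h$.

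The boundaries of all these regions are called \emph{walls}. For a given site, its cells and the exterior of its ball are called \emph{chambers}. Let $\Gamma\subset\B$ be the union of the arcs of Lefschetz critical values, the equators of the indefinite lenses, and the sets where at least three chambers of one site meet.

We may assume that these pieces of~$\Gamma$ are mutually disjoint. For the first two kinds, perturb~$F$ at the outset by composing it near each arc or wrinkle with a small rotation of~$S^2$, cut off among the regular points. For the third kind, choose the balls and decompositions generically. Likewise at most four chambers of a site meet at a point, and no edge of~$\Gamma$ is horizontal at a vertex.

For $b$ off the walls and off~$\Gamma$, define a compact oriented surface~$S(b)$ in three steps.
\begin{enumerate}[(1)]
\item For each auxiliary circle whose region contains~$b$, make the corresponding hole in~$F_b$. For every other auxiliary circle, add a disjoint disk bounded by it.
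\item Attach all the handles.
\item Perform surgery on~$\gamma_h$ for each handle whose region contains~$b$.
\end{enumerate}
The boundary of~$S(b)$ does not depend on~$b$. Just outside the ball of a site, adding the disjoint disk is the same as making the hole and then performing surgery on the circle $|w|=2$. We regard this circle as the curve of the exterior chamber.

\begin{lemma}\label{L:system}
The surfaces~$S(b)$ form a local system on $\B\setminus\Gamma$, with identifications defined up to isotopy relative to the boundary. The monodromy around an edge of~$\Gamma$ is a Dehn twist or its inverse.
\end{lemma}
\begin{proof}
Fix $b_0\in\B$. The critical points, the surgery curves and the appearing holes over~$b_0$ form the disjoint compact sets listed below. Choose small disjoint regular neighborhoods of them. Outside these neighborhoods the surfaces form a trivial bundle for $b$ near~$b_0$. We check that, if $b_0\notin\Gamma$, the remaining part of~$S(b)$ is a union of disks. The identifications then extend uniquely up to isotopy. They are compatible as $b_0$ varies, because the neighborhoods for a nearby point can be chosen inside those for~$b_0$.

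\emph{Sites.} The curves of the chambers containing~$b_0$ form a bouquet at $w=2$. If $b_0\in\partial B$, no other arc crosses $|w|=2$, since $T$ and the arc~$\kappa_b$ are used only over~$\Int B$. For one or two curves, surgery on any one of them turns the neighborhood into disks. For three curves, Lemma~\ref{L:three} gives the monodromy.

\emph{Interior points of~$\Lambda^*$.} There is one curve, and surgery gives two disks.

\emph{Indefinite folds.} These lie over both faces of an indefinite lens and over the upper face of a definite one. The curve~$\gamma_h$ passes through the vertex of a cone, from one nappe to the other. On the side of~$\Lambda^*$ the cone opens to an annulus. The neighborhood is then a one-holed torus, which surgery on~$\gamma_h$ turns into a disk. On the other side there is no surgery, and the neighborhood consists of two disks joined by a band.

\emph{The other walls of a definite wrinkle.} At the lower face, a sphere with one hole replaces the disjoint disk. At the top of the crescent, $\gamma_h$ and a small circle about~$q(b)$ form a bouquet of two curves, as for a site. At the equator, take a neighborhood of the union of $\kappa_{b_0}$, the handle and the disjoint disk. Outside~$R$ this consists of two disks joined by the handle. Inside~$\Lambda$ the same holds, with the punctured sphere as the second disk. Inside~$\Lambda^*$ it is an annulus whose boundary components are joined by the handle, and surgery on~$\gamma_h$ again gives a disk.

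\emph{The equator of an indefinite wrinkle.} Inside the lens and near the equator, the two vanishing cycles are the circles $\alpha\subset\{y=-z\}$ and $\beta\subset\{y=z\}$ through $(\xi(b),0,0)$. Together with $\gamma=\gamma_h$ they form a bouquet, with neighborhood~$N$. Just outside the two faces we see $N_\alpha$ and~$N_\beta$, while inside we see~$N_\gamma$. Crossing a face gives the canonical identification. So does passing around the cusp on the outside, since that transport is the identity away from a neighborhood of $\alpha\cup\beta$. By Lemma~\ref{L:three} the monodromy is $t_{[\alpha\beta\gamma]}^{\pm1}$.

\emph{Lefschetz points.} The monodromy is the usual Dehn twist or its inverse.
\end{proof}

\subsection{The proof of Theorem~\ref{T:B}}
Call a handle or an auxiliary circle \emph{active} at time~$t$ if its region meets $\{t\}\times S^2$. The feet of an active handle lie on~$\partial P$ or on active circles. Over $\{t\}\times S^2$, the inactive handles and the disks of inactive circles are fixed by all identifications, and we delete them.

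For all but finitely many~$t$, Lemma~\ref{L:system} now gives a word~$r_t$ in Dehn twists with trivial product, defined up to Hurwitz equivalence. Its class is locally constant in~$t$. The words $r_0$ and $r_1$ are the relations of the two given fibrations. We show that at each exceptional time the word changes by Hurwitz equivalence, stabilization or its inverse. These operations preserve connectedness of the page and non-triviality of the curves in homology. So it follows inductively that each $r_t$ is a relation, and Lemma~\ref{L:stab}(i) finishes the proof.

Events at different points of the same level can be treated one after another. By symmetry in~$t$ we need not discuss deaths separately from births. Each cell is convex in the coordinates of its ball, so it becomes active exactly once, at its lowest point. This point is the bottom of the ball, or a minimum of an edge of~$\Gamma$ on the boundary sphere, or a vertex from which three edges go up.

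Conversely, exactly one cell is born at each point of these three kinds. At a minimum of an edge, it is the cell on the upper side of the wall bounded by that edge. At a vertex, it is the chamber spanned by the three upward edges. That chamber is not the exterior, whose three edges positively span a plane. The following cases therefore cover all events.

\smallskip
\emph{(a) The bottom of a ball, or the birth of a definite wrinkle.} A disk becomes active, together with a handle joining it to the rest of the surface. This does not change the page up to diffeomorphism, and no part of~$\Gamma$ is involved.

\smallskip
\emph{(b) A minimum of an edge on a boundary sphere, or the birth of an indefinite wrinkle.} One handle~$h$ becomes active and two letters appear. Both are twists about the boundary of a neighborhood of the same bouquet of three curves, one of which is~$\gamma_h$. This boundary curve crosses the cocore of~$h$ once. The two letters are inverse, because a loop around both contracts in $\B\setminus\Gamma$. The other letters can be read off at an earlier level, so they avoid~$h$. This is a stabilization.

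\smallskip
\emph{(c) A vertex with two upward edges.} Four chambers meet, and a small sphere about the vertex is divided like the surface of a tetrahedron. The four monodromies on this sphere are supported in the one-holed torus of Lemma~\ref{L:four}. The two upper edges bound a common wall. Using paths that run together to this wall and then along it, we obtain twists about curves that meet once, by Lemma~\ref{L:four}. The same holds for the two lower edges. The upper and lower words have the same product, so by Lemma~\ref{L:two} they differ by Hurwitz moves.

\smallskip
\emph{(d) A vertex with three upward edges.} Number the chambers $1,\dots,4$, with $4$ the new cell, and let $\gamma_1,\dots,\gamma_4$ be their curves. Choose a base point in chamber~$1$, next to the wall with chamber~$2$. Paths along this wall reach the downward edge and one upward edge. They give letters $y$ and~$x_3$, with curves $[\gamma_1\gamma_2\gamma_3]$ and $[\gamma_1\gamma_2\gamma_4]$, which meet once. The other two upward edges bound the wall between chambers $3$ and~$4$. As in~(c), they give letters $x_1,x_2$ whose curves meet once. We choose the paths so that $x_1x_2x_3=y$.

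Applying Lemma~\ref{L:two} to $x_1x_2=yx_3^{-1}$ gives a Hurwitz equivalence
\[
(x_1,x_2,x_3)\sim(y,\,x_3^{-1},\,x_3).
\]
The curve of~$x_3$ crosses the cocore of the new handle once. The letter~$y$ and all remaining letters form the word of the earlier level and avoid this handle. So this event is also a stabilization. \qed

\section{Applications to Smooth 4--Manifolds}\label{S:applications}

By Theorem~\ref{T:A}, an invariant of closed spin$^c$ 4--manifolds is the same as a function of relations that is unchanged by Hurwitz equivalence and stabilization. No homotopy class of maps has to be fixed. Moreover, whether a given word is a relation is a question about the word problem in~$\Mod(P)$ and about~$H_1(P)$.

For a relation with $n$ letters, the handle decomposition gives
\[
\pi_1X(r)=\pi_1P/\langle\!\langle c_1,\dots,c_n\rangle\!\rangle,
\qquad \chi(X(r))=2\chi(P)+n.
\]
The empty relation on the disk describes~$S^4$. A homotopy sphere has only one spin$^c$ structure, so we obtain the following.

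\begin{corollary}
Oriented diffeomorphism classes of homotopy 4--spheres correspond bijectively to stable equivalence classes of relations with $2b_1(P)$ letters whose curves normally generate~$\pi_1P$. Such a relation describes~$S^4$ if and only if it is stably equivalent to the empty relation on the disk.
\end{corollary}

\begin{remark}
The proof gives no bound on the number of stabilizations. It also compares fibrations only up to isomorphism. We do not show that two fibrations of the same spin$^c$ manifold become isotopic after stabilization.
\end{remark}

\appendix
\renewcommand{\thesection}{\Roman{section}}
\section{Choosing Disjoint Tails}\label{S:appendix}

Here we prove the lemma used in Proposition~\ref{P:tails}. Tails are understood to avoid those of earlier sites. The first half of the proof is Hatcher's surgery argument for arc complexes~\cite{Hat}.

\begin{lemma}\label{L:cover}
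Suppose that a site has a tail over every point of its ball~$B$. Then $B$ has a finite open cover, with a family of tails over each member, such that any two of these families are disjoint over the intersection of their members.
\end{lemma}
\begin{proof}
A \emph{complex of tails} over~$b$ is a finite simplicial complex with a tail assigned to each vertex, such that adjacent vertices have disjoint tails. We claim that every such complex~$K$ is null-homotopic in a larger one.

Suppose that a tail $\tau'$ is disjoint from a vertex~$\tau$ and from all its neighbors. Cone off the closed star of~$\tau$ with~$\tau'$. In the enlarged complex, $K$ is homotopic to the copy in which $\tau'$ replaces~$\tau$. Using such replacements, first put the tails in general position with each other and with an auxiliary tail~$\sigma$.

Consider the last intersection point along~$\sigma$, and let $\tau$ be the tail through it. Let $\tau'$ run beside~$\tau$ from~$J$ to this point, on the side where the final segment of~$\sigma$ leaves, and then beside that segment. It is disjoint from~$\tau$ and its neighbors, and it meets~$\sigma$ fewer times than $\tau$ does. After finitely many replacements all tails miss~$\sigma$, and we cone off with~$\sigma$. This proves the claim.

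A \emph{patch} is a compact set $C\subset B$ together with a finite complex whose vertices are families of tails defined near~$C$, adjacent families being disjoint there. We construct finite collections $\mathcal P_0,\dots,\mathcal P_3$ of patches, such that the interiors of the sets in each collection cover~$B$. For $\mathcal P_0$ use single families.

Given the earlier collections and $b\in B$, take the union of the complexes of all earlier patches whose sets contain~$b$. By the claim it is null-homotopic in a larger complex of tails over~$b$. Extend this complex over a compact neighborhood of~$b$ so small that it meets only those earlier sets which contain~$b$. Finitely many of these patches form the next collection.

Triangulate $B$ so finely that each simplex lies in a set of each collection. Assign to every $k$--simplex a patch of~$\mathcal P_k$ containing it. The complexes assigned to its proper faces lie in its own complex, and their union is null-homotopic there. By induction over the skeleta we obtain a continuous map from~$B$ to the union of all the complexes, taking each simplex into its assigned complex. The preimages of the open stars of the vertices form the required cover.
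\end{proof}

\begin{thebibliography}{EGM}

\bibitem[APZ]{APZ} N.~Apostolakis, R.~Piergallini and D.~Zuddas, \emph{Lefschetz fibrations over the disc}, Proc. Lond. Math. Soc. \textbf{107} (2013); arXiv:1104.4536.

\bibitem[Au]{Au} D.~Auroux, \emph{A stable classification of Lefschetz fibrations}, Geom. Topol. \textbf{9} (2005).

\bibitem[BH]{BH} S.~Behrens and K.~Hayano, \emph{Elimination of cusps in dimension 4 and its applications}, arXiv:1210.5948.

\bibitem[ES]{ES} C.~Earle and A.~Schatz, \emph{Teichm\"uller theory for surfaces with boundary}, J. Differential Geom. \textbf{4} (1970).

\bibitem[EGM]{EGM} Y.~Eliashberg, S.~Galatius and N.~Mishachev, \emph{Madsen--Weiss for geometrically minded topologists}, Geom. Topol. \textbf{15} (2011).

\bibitem[EM1]{EM1} Y.~Eliashberg and N.~Mishachev, \emph{Wrinkling of smooth mappings and its applications.~I}, Invent. Math. \textbf{130} (1997).

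\bibitem[EM2]{EM2} Y.~Eliashberg and N.~Mishachev, \emph{Wrinkled embeddings}, Contemp. Math. \textbf{498} (2009); arXiv:1108.1265.

\bibitem[EF]{EF} J.~Etnyre and T.~Fuller, \emph{Realizing 4--manifolds as achiral Lefschetz fibrations}, Int. Math. Res. Not. (2006); arXiv:math/0510008.

\bibitem[GK1]{GK1} D.~Gay and R.~Kirby, \emph{Constructing Lefschetz-type fibrations on four-manifolds}, Geom. Topol. \textbf{11} (2007).

\bibitem[GK2]{GK2} D.~Gay and R.~Kirby, \emph{Indefinite Morse 2--functions: broken fibrations and generalizations}, Geom. Topol. \textbf{19} (2015).

\bibitem[GK3]{GK3} D.~Gay and R.~Kirby, \emph{Trisecting 4--manifolds}, Geom. Topol. \textbf{20} (2016).

\bibitem[GG]{GG} E.~Giroux and N.~Goodman, \emph{On the stable equivalence of open books in three-manifolds}, Geom. Topol. \textbf{10} (2006).

\bibitem[GS]{GS} R.~Gompf and A.~Stipsicz, \emph{4--manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

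\bibitem[Har]{Har} J.~Harer, \emph{Pencils of curves on 4--manifolds}, Ph.D. thesis, University of California, Berkeley, 1979.

\bibitem[Hat]{Hat} A.~Hatcher, \emph{On triangulations of surfaces}, Topology Appl. \textbf{40} (1991).

\bibitem[Ka]{Ka} S.~Kamada, \emph{Braid and knot theory in dimension four}, Math. Surveys Monogr. 95, Amer. Math. Soc., 2002.

\bibitem[LR]{LR} S.~Lambropoulou and C.~Rourke, \emph{Markov's theorem in 3--manifolds}, Topology Appl. \textbf{78} (1997).

\bibitem[LP]{LP} F.~Laudenbach and V.~Po\'enaru, \emph{A note on 4--dimensional handlebodies}, Bull. Soc. Math. France \textbf{100} (1972).

\bibitem[Le]{Le} Y.~Lekili, \emph{Wrinkled fibrations on near-symplectic manifolds}, Geom. Topol. \textbf{13} (2009).

\bibitem[Wi1]{Wi1} J.~Williams, \emph{The $h$--principle for broken Lefschetz fibrations}, Geom. Topol. \textbf{14} (2010).

\bibitem[Wi2]{Wi2} J.~Williams, \emph{Uniqueness of surface diagrams of smooth 4--manifolds}, arXiv:1103.6263.

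\end{thebibliography}

\end{document}
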